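\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\upshape(\arabic*)}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Oc}{\mathcal O}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Newforms with a Hecke field of degree nine]{Infinitely many newforms with a Hecke field of degree nine}
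\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many newforms of weight $2$ and trivial character, no two of them twists of each other, whose Hecke field is $\Q(\zeta_{27})^+$. They have neither complex multiplication nor inner twists, and each level is $19^2\cdot107^2$ times a squarefree integer. This disproves the finiteness in degree at least $7$ predicted by Cowan and Martin, in its version for arbitrary levels.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f$ be a newform of weight $2$ and trivial character. Its Fourier coefficients generate a totally real number field $K_f$, the Hecke field, and $d=[K_f:\Q]$ is called the degree of $f$. Shimura attached to $f$ a simple abelian variety $A_f/\Q$ of dimension $d$ with $\End_\Q(A_f)\otimes\Q=K_f$. Conversely, by the work of Ribet \cite{Rib04} and the proof of Serre's modularity conjecture \cite{KW09,Kis09}, every simple abelian variety over $\Q$ with real multiplication defined over $\Q$ is isogenous to some $A_f$.

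Newforms of small degree are scarce. Serre \cite{Ser97} showed that the proportion of eigenforms of bounded degree tends to zero when the level grows and stays coprime to a fixed prime. One is led to ask which degrees occur infinitely often. Quadratic twisting preserves the Hecke field, so one either restricts to squarefree levels or counts twist classes. In the second case, forms with complex multiplication (CM) are set aside.

Elliptic curves give infinitely many classes of degree $1$. For $d=2$, Cowan and Martin \cite[Prop.~1.4]{CM23} use families of curves of genus $2$ to obtain $\gg X^{1/3}$ classes of level at most $X$. Families of Jacobians with real multiplication by $\Q(\zeta_k)^+$ exist for arbitrarily large $k$, see \cite{Mes91,TTV91,Ell01}. The difficulty is to define both the curves and the endomorphisms over $\Q$. In Mestre's construction this can be done by starting from an elliptic curve with a rational point of order $k$, and Mazur's theorem \cite{Maz77} then gives $[\Q(\zeta_k)^+:\Q]\le3$.

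Martin \cite[Question~3.1]{Mar21} suggested that the supply runs out in large degree. On the basis of a random model for Hecke polynomials and of extensive computations, Cowan and Martin \cite[Conj.~1.1]{CM23} conjectured that the number of newforms of degree $d$ and squarefree level at most $X$ is $O(X^{1-d/6+\varepsilon})$, hence finite for $d\ge7$. Their model does not depend on the level being squarefree, and in \cite[Rem.~1.3]{CM23} they put forward as plausible the same statement for quadratic twist classes of non-CM newforms of arbitrary level. We show that this finiteness statement is false.

\subsection{The setup and results}
Let $F=\Q(\zeta_{27})^+$, a field of degree $9$. An inner twist of a non-CM newform $f$ is a relation $f^\tau=f\otimes\nu$, where $\tau$ is an embedding of $K_f$ and $\nu$ is a nontrivial Dirichlet character.

\begin{thm}[Thm.~\ref{thm:level} and Prop.~\ref{prop:count}]\label{thm:main}
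There are newforms $f_j$ of weight $2$ and trivial character, indexed by the positive integers $j$ prime to $3$, with the following properties.
\begin{enumerate}
\item The Hecke field of $f_j$ is $F$, and $f_j$ has neither CM nor inner twists.
\item The level of $f_j$ is $19^2\cdot107^2\cdot M_j$, where $M_j$ is squarefree and prime to $19\cdot107$, and $\log M_j\ll j^2$.
\item If $j$ is large enough and $i<j$, then $M_i\ne M_j$, and $f_j$ is not a twist of a Galois conjugate of $f_i$.
\end{enumerate}
In particular, the newforms of degree $9$ without CM and of level at most $X$ represent $\gg\sqrt{\log X}$ twist classes.
\end{thm}

\begin{thm}[Cor.~\ref{cor:av}]\label{thm:av}
There are infinitely many abelian varieties $A/\Q$ of dimension $9$, pairwise non-isogenous over $\Qb$, such that
\[\End_\Q(A)\otimes\Q=\End_{\Qb}(A)\otimes\Q=F.\]
They can be chosen semistable away from $19$ and $107$.
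\end{thm}

\begin{rem}
Our levels are not squarefree, and we do not decide whether there are infinitely many newforms of squarefree level and of some fixed degree $d\ge7$. The square factors cannot be removed by twisting, since inertia acts through a group of order $9$ at $19$ and of order $27$ at $107$. The local type at $107$ forces $K_{f_j}\supseteq F$. The content of Thm.~\ref{thm:main} is that equality holds infinitely often.
\end{rem}

\subsection{The method}
Our abelian varieties are factors of Jacobians of dihedral covers of curves of genus $0$. That such covers give real multiplication is well known, see Ries \cite{Rie83} and the papers \cite{Mes91,TTV91,Ell01} mentioned above. To get past Mazur's bound, we start from an isogeny of degree $9$ and enlarge it to a cyclic cover of degree $27$ that is ramified at two conjugate points. Such a cover exists over $\Q$, with constant Galois group, as soon as the image of a suitable point under the descent map of the dual isogeny is a primitive cube root of unity. This is a geometric form of Albert's criterion, by which a cyclic extension of degree $9$ of a field containing $\mu_3$ embeds in one of degree $27$ if and only if the cube roots of unity are norms. We exhibit a point of this kind, of infinite order, on the curve
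\[y^2-17xy+27000y=x^3.\]
Its multiples give the forms $f_j$.

\subsection{The structure of the paper}
Section~\ref{sect:curve} contains the descent, and with it all the numerical input. The covers and the abelian varieties are constructed in Section~\ref{sect:cover}. In Section~\ref{sect:tame} we compute the eigenvalues of inertia at the primes other than $3$, and in Section~\ref{sect:toric} we find primes of potentially toric reduction, among them $3$. The main theorems are deduced in Section~\ref{sect:forms}.

\subsection{Notation and conventions}
Let $G_\Q=\Gal(\Qb/\Q)$. We fix a primitive cube root of unity $\omega$ and put $L=\Q(\omega)$ and $\sqrt{-3}=1+2\omega$. The conjugate of an element of $L$, or of a point over $L$, is marked by a bar. Let $\eta\colon G_\Q\to\{\pm1\}$ be the character of $L/\Q$ and let $\epsilon\colon G_\Q\to\Z_3^\times$ be the cyclotomic character. They are congruent modulo $3$, and we put
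\[c(\sigma)=\frac{\epsilon(\sigma)-\eta(\sigma)}{3}\in\Z_3.\]
The origin of an elliptic curve is $O$, and $(P)$ is the divisor of a point $P$. Galois representations of newforms are normalized so as to occur in $H^1$. We write $\Q_p^{\mathrm{ur}}$ for the maximal unramified extension of $\Q_p$ and $I_p$ for its absolute Galois group.

\section{An elliptic curve with a point of order nine}\label{sect:curve}

\subsection{The curves $E'$ and $E$}\label{subs:curves}
Let $E'/\Q$ be the elliptic curve
\[y^2-17xy+27000y=x^3.\]
Its discriminant is $-30^9\cdot19^3\cdot107$, which is prime to $c_4=17\cdot652913$. So $E'$ is semistable. It has type $\mathrm I_9$ at $2$, $3$ and $5$, type $\mathrm I_3$ at $19$, and type $\mathrm I_1$ at $107$. The node of the reduction is $(0,0)$ modulo $2$, $3$ and $5$, and it is $(8,1)$ modulo $19$.

The point $P_3=(0,0)$ has order $3$. Let $P_9=(540,6480)$. Then $2P_9=(-600,-7200)$, and $P_9$, $2P_9$, $P_3$ lie on the line $y=12x$. Hence $3P_9=-P_3$, and $P_9$ has order $9$. We put
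\[\phi\colon E'\longrightarrow E:=E'/\langle P_9\rangle\]
and denote by $\hat\phi$ the dual isogeny. Cartier duality identifies the Galois module $\ker\hat\phi$ with $\mu_9$. We thus have a descent map
\[\kappa\colon E'(L)\longrightarrow H^1(L,\ker\hat\phi)=L^\times/L^{\times9},\]
which commutes with conjugation.

\begin{lem}\label{lem:bad}
\begin{enumerate}
\item Let $p\in\{2,3,5\}$. There is $q\in\Q_p$ of valuation $1$ such that, over $\Q_p$, the isogeny $\phi$ is the natural map $\Gm/q^{9\Z}\to\Gm/q^\Z$. The kernel of $\hat\phi$ is the image of $\mu_9\subset\Gm$.
\item Let $(p,e)$ be $(19,3)$ or $(107,9)$. Then $E$ has type $\mathrm I_e$ at $p$, and $\ker\hat\phi$ maps onto the geometric component group.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The reduction $y^2-17xy=x^3$ is split, and $P_3$ reduces to its node. So $\langle P_9\rangle$ maps isomorphically onto the component group $\Z/9\Z$. One of its generators is therefore represented by an element $q\in\Q_p^\times$ of valuation $1$, and $q^9$ is the Tate parameter of $E'$. The dual isogeny is induced by $z\mapsto z^9$.

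(2) Over $\Q_p^{\mathrm{ur}}$, the curve $E'$ is a Tate curve whose parameter $q'$ has valuation $9/e$. The group $\langle P_9\rangle$ maps onto its component group. This is trivial for $p=107$, and for $p=19$ it holds because $P_9$ reduces to $(8,1)$. So $\langle P_9\rangle$ is generated by $\mu_e$ and the class of an element $t$ of valuation $1$. It follows that $E=\Gm/t^{e\Z}$ and that $\phi$ is induced by $z\mapsto z^e$. A ninth root of $q'$ is sent by $\phi$ to an element of $\ker\hat\phi$ of valuation $1$.
\end{proof}

\begin{prop}\label{prop:point}
Let $z=(\sqrt{-3})^3(661+186\omega)/53$ and $R=(-z\bar z,\ \omega z^3)$. Then $R$ is a point of infinite order in $E'(L)$, it satisfies $\bar R=-R$, and $\kappa(R)=\omega^{\pm1}$.
\end{prop}

\begin{proof}
Write $R=(x,y)$ and $\gamma=661+186\omega$. We have
\[\gamma\bar\gamma=348571,\qquad \omega\gamma^3=-175198050+51437719\,\omega .\]
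Since $\Tr_{L/\Q}(\sqrt{-3}(a+b\omega))=-3b$ for $a,b\in\Q$, this gives
\[x=-\frac{27\cdot348571}{53^2},\qquad y+\bar y=-\frac{243\cdot51437719}{53^3}.\]
The identity
\[9\cdot51437719=462939471=53\,(17\cdot348571+1000\cdot53^2)\]
shows that $y+\bar y=17x-27000$. Clearly $y\bar y=-x^3$. Thus $y$ and $\bar y$ are the two roots of the equation of $E'$ above $x$, so $R\in E'(L)$ and $\bar R=-R$. As $53\nmid348571$, the point $R$ lies in the kernel of reduction at the odd unramified prime $53$. This kernel is torsion-free, so $R$ has infinite order.

We claim that $\kappa(R)$ has valuation divisible by $9$ at every prime $\mathfrak p$ of $L$. If $\bar{\mathfrak p}=\mathfrak p$, this follows from $\kappa(R)\overline{\kappa(R)}=\kappa(R+\bar R)=1$. Suppose that $\mathfrak p$ lies over a split prime $p$. The only split prime of bad reduction is $19$, and $x\equiv11\not\equiv8\pmod{19}$. So $R$ has nonsingular reduction at $\mathfrak p$. Since $p\ne3$, it becomes divisible by $9$ over $\Q_p^{\mathrm{ur}}$, and the claim follows.

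The field $L$ has class number $1$ and unit group $\mu_6$, so $\kappa(R)$ is a power of $\omega$. Modulo cubes, $\kappa$ is the descent map for the dual of $E'\to E'/\langle P_3\rangle$. Up to inversion, this map is given by the function $y$, whose divisor is $3(P_3)-3(O)$ (see \cite[Exercise~10.1]{Sil09}). Since $y(R)=\omega z^3$ is not a cube, $\kappa(R)\ne1$.
\end{proof}

\begin{cor}\label{cor:datum}
There are a generator $T_1$ of $\ker\hat\phi$ and a point $D_1\in E(\Qb)$ of infinite order such that
\begin{equation}\label{eq:datum}
\sigma D_1=\eta(\sigma)D_1+c(\sigma)T_1\qquad\text{for all }\sigma\in G_\Q.
\end{equation}
\end{cor}

\begin{proof}
Choose $D_1$ with $\hat\phi(D_1)=R$ and a generator $T_1$ of $\ker\hat\phi$. The maps
\[\sigma\mapsto\eta(\sigma)\,\sigma D_1-D_1\qquad\text{and}\qquad
\sigma\mapsto\eta(\sigma)c(\sigma)T_1=\frac{\eta(\sigma)\epsilon(\sigma)-1}{3}\,T_1\]
are cocycles with values in $\ker\hat\phi\otimes\eta=\mu_9\otimes\eta$. Over $L$, the first has class $\kappa(R)$. If $T_1$ corresponds to $\zeta^3$ with $\zeta\in\mu_{27}$, then the second restricts to $\sigma\mapsto\sigma\zeta/\zeta$, whose class is the primitive cube root of unity $\zeta^9$. By Prop.~\ref{prop:point}, the two classes agree over $L$ after a possible change of the sign of $T_1$. They then agree over $\Q$, because $[L:\Q]$ is prime to $3$. Translating $D_1$ by an element of $\ker\hat\phi$ makes the cocycles equal, which is \eqref{eq:datum}.
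\end{proof}

\section{Dihedral covers and real multiplication}\label{sect:cover}

\subsection{The setup}\label{subs:setup}
We put $Q_1=3D_1-T_1$. This point has infinite order, and \eqref{eq:datum} gives $\sigma Q_1=\eta(\sigma)Q_1$. Until the end of Section~\ref{sect:toric} we fix a positive integer $j$ prime to $3$, and we set
\[D=4jD_1,\qquad T=4jT_1,\qquad Q=4jQ_1=3D-T.\]
Then $T$ generates $\ker\hat\phi$, and the pair $(D,T)$ again satisfies \eqref{eq:datum}.

Since $\bar Q=-Q$, the formula
\[\sigma*P=\begin{cases}\sigma P&\text{if }\eta(\sigma)=1,\\ \sigma P+Q&\text{if }\eta(\sigma)=-1\end{cases}\]
defines a descent datum on $E_L$. Let $Y/\Q$ be the resulting curve of genus $1$; we identify $Y_L$ with $E_L$. The points $O$ and $Q$ are conjugate on $Y$, so $U=Y\setminus\{O,Q\}$ is defined over $\Q$. The involution $\iota\colon P\mapsto Q-P$ commutes with the action $*$ and exchanges $O$ and $Q$. It is therefore an automorphism of $U$ over $\Q$.

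As $9Q-27D=-9T=O$, there is a function $h\in\Qb(E)$ with
\begin{equation}\label{eq:divh}
\dv h=9\bigl((Q)-(O)\bigr)-27\bigl((D)-(O)\bigr).
\end{equation}
It defines a Kummer class $[h]\in H^1(U_{\Qb},\mu_{27})$.

\begin{lem}\label{lem:class}
The class $[h]$ has order $27$. It satisfies $\iota^*[h]=-[h]$ and $\sigma[h]=\epsilon(\sigma)[h]$ for all $\sigma\in G_\Q$.
\end{lem}

\begin{proof}
Recall that a divisor of degree $0$ on $E$ is principal if and only if its sum is $O$. The sum of $\frac13\dv h$ is $-3T\ne O$. So $h$ is not a cube, and $[h]$ has order $27$. Next,
\[\dv(h\cdot\iota^*h)=-27\bigl((D)-(O)+(Q-D)-(Q)\bigr)\]
is $27$ times a principal divisor.

Let $\sigma\in G_\Q$, and write $\eta$, $\epsilon$, $c$ for the values at $\sigma$. The action $*$ multiplies $(Q)-(O)$ by $\eta$, and $\epsilon=\eta+3c$. Hence $\sigma*\dv h-\epsilon\dv h=-27Z$, where
\[Z=c\bigl((Q)-(O)\bigr)+(\sigma*D)-(\sigma*O)-\epsilon\bigl((D)-(O)\bigr).\]
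Here we may replace $c$ by an integer congruent to it modulo $9$, and $\epsilon$ by the corresponding integer $\eta+3c$. By \eqref{eq:datum}, the sum of $Z$ is
\[cQ+\eta D+cT-(\eta+3c)D=c\,(Q+T-3D)=O.\]
So $Z$ is principal.
\end{proof}

\begin{prop}\label{prop:cover}
There is a smooth, projective, geometrically connected curve $C/\Q$ with automorphisms $s$ and $\tilde\iota$, both defined over $\Q$, such that
\begin{enumerate}
\item $s$ has order $27$, $\tilde\iota^{\,2}=1$, and $\tilde\iota s\tilde\iota=s^{-1}$;
\item $C/\langle s\rangle=Y$, and $\Qb(C)=\Qb(E)(h^{1/27})$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a generator of $\mu_{27}$. By Lemma~\ref{lem:class}, it turns $[h]$ into a $G_\Q$-invariant class in $H^1(U_{\Qb},\Z/27\Z)$. Consider the exact sequence
\[H^1(U,\Z/27\Z)\to H^1(U_{\Qb},\Z/27\Z)^{G_\Q}\to H^2(\Q,\Z/27\Z)\to H^2(U,\Z/27\Z).\]
The last map is injective, because $U$ has the point $2Q$ over the quadratic field $L$. So our class lifts to some $\psi\in H^1(U,\Z/27\Z)$. By Lemma~\ref{lem:class}, $\frac12(\psi-\iota^*\psi)$ is another lift, and we may assume that $\iota^*\psi=-\psi$.

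Let $C$ be the smooth completion of the torsor $\psi$, and let $s$ be the action of $1\in\Z/27\Z$. The curve is geometrically connected since $[h]$ has order $27$. The relation $\iota^*\psi=-\psi$ gives a lift $\tilde\iota$ of $\iota$ over $\Q$ that conjugates $s$ to $s^{-1}$. Then $\tilde\iota^{\,2}$ is a power of $s$ that commutes with $\tilde\iota$, so it is trivial.
\end{proof}

\subsection{The abelian variety}\label{subs:av}
We define abelian subvarieties of $\Jac C$ over $\Q$ by
\[B=(s^9-1)\Jac C,\qquad A=(1+\tilde\iota)B.\]
The ring $\Z[s]$ acts on $B$ through $\Z[\zeta_{27}]$, and $s+s^{-1}$ preserves $A$. Let $\ell$ be a prime. Each of the $18$ faithful characters $\alpha\colon\Z/27\Z\to\Qb_\ell^\times$ gives a lisse sheaf $\Lc_\alpha$ of rank $1$ on $U$, and we put
\[V_\alpha=H^1_c(U_{\Qb},\Lc_\alpha).\]

\begin{prop}\label{prop:rm}
Each $V_\alpha$ is a representation of $G_\Q$ of dimension $2$ with determinant $\Qb_\ell(-1)$. We have $V_\alpha\cong V_{\alpha^{-1}}$ and
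\[H^1(A_{\Qb},\Qb_\ell)\cong\bigoplus_{\{\alpha,\alpha^{-1}\}}V_\alpha.\]
In particular, $\dim A=9$ and $F\subseteq\End_\Q(A)\otimes\Q$.
\end{prop}

\begin{proof}
The sheaf $\Lc_\alpha$ is geometrically nontrivial and $U_{\Qb}$ has Euler characteristic $-2$. So $H^i_c(U_{\Qb},\Lc_\alpha)=0$ for $i\ne1$, and $\dim V_\alpha=2$. By \eqref{eq:divh}, $\Lc_\alpha$ has local monodromy of order $3$ at both $O$ and $Q$. Hence the $V_\alpha$ are the eigenspaces of $s$ in $H^1(C_{\Qb},\Qb_\ell)$ for the primitive $27$th roots of unity, and their sum is $H^1(B_{\Qb},\Qb_\ell)$. The involution $\tilde\iota$ exchanges $V_\alpha$ and $V_{\alpha^{-1}}$, which gives the decomposition. Finally, $(u,v)\mapsto u\cup\tilde\iota^*v$ is a perfect, alternating, $G_\Q$-equivariant pairing on $V_\alpha$ with values in $\Qb_\ell(-1)$.
\end{proof}

\section{Inertia at the primes other than three}\label{sect:tame}

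Let $p\ne3$ and $\ell\ne p$, and put $K=\Q_p^{\mathrm{ur}}$. The characters $\eta$ and $\epsilon$ are trivial on $I_p$. So $Y_K=E_K$, the points $D$, $T$ and $Q$ are rational over $K$, and $\mu_{27}\subset K$. After scaling $h$, we may suppose that $h\in K(E)$ and that $\psi$ restricts to the Kummer class of $h$ on $U_K$. For $\alpha$ as in \ref{subs:av}, let $\theta_\alpha$ be the character of $I_p$ obtained in the same way from $\alpha$ and the Kummer class of $p$. The $\theta_\alpha$ are the $18$ characters of $I_p$ of order $27$.

\subsection{A semistable model}\label{subs:model}
We start from the minimal regular model of $E_K$. As long as the sections $O$ and $Q$ meet, we blow up their common point. This yields a regular semistable model $\Ec$ on which they are disjoint. For a component $\Gamma$ of the special fiber, we put $m(\Gamma)=\ord_\Gamma h$. We write $\Gamma^\circ$ for what remains of $\Gamma$ after removing the nodes of the special fiber and the reductions of $O$ and $Q$.

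The divisor of $h$ on $\Ec$ has degree $0$ on every component. With \eqref{eq:divh} this gives
\begin{equation}\label{eq:balance}
\sum_{\Gamma'\ne\Gamma}\bigl(m(\Gamma')-m(\Gamma)\bigr)(\Gamma'\cdot\Gamma)+9\,(Q\cdot\Gamma)-9\,(O\cdot\Gamma)\equiv0\pmod{27}.
\end{equation}

The next lemma is a version with coefficients of A'Campo's formula \cite{AC75}.

\begin{lem}\label{lem:acampo}
In the Grothendieck group of representations of $I_p$ we have
\[[V_\alpha]=-\sum_\Gamma\chi_c(\Gamma^\circ)\,\bigl[\theta_\alpha^{m(\Gamma)}\bigr].\]
If $\Ec$ is smooth, then $I_p$ acts on $V_\alpha$ by scalars.
\end{lem}

\begin{proof}
Let $R\Psi$ be the complex of nearby cycles of the extension by zero of $\Lc_\alpha$ to $E_K$. By proper base change, its cohomology on the special fiber is $H^*_c(U_{\overline K},\Lc_\alpha)$. We compute the contribution of each stratum.

Near $\Gamma^\circ$, the function $h$ is locally the product of $p^{m(\Gamma)}$, a unit and a $27$th power. So $\Lc_\alpha\otimes\theta_\alpha^{-m(\Gamma)}$ extends to a lisse sheaf across $\Gamma^\circ$. Hence $R\Psi|_{\Gamma^\circ}$ is a lisse sheaf of rank $1$ on which $I_p$ acts by $\theta_\alpha^{m(\Gamma)}$. This sheaf has order prime to $p$, so its Euler characteristic is $\chi_c(\Gamma^\circ)$.

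At the reductions of $O$ and $Q$ the stalk of $R\Psi$ vanishes, since $\Lc_\alpha$ is tamely ramified along these sections (\cite[Exp.~XIII, Lemme~2.1.11]{SGA7}).

At a node, $\Ec$ is given \'etale locally by $uv=p$, and $h$ equals $u^av^b=u^{a-b}p^b$ up to a $27$th power. The stalk of $R\Psi$ is the cohomology of an annulus with coefficients in the Kummer sheaf of $u^{a-b}$, twisted by $\theta_\alpha^b$ (cf.~\cite[Exp.~I, \S3]{SGA7}). It vanishes if $a\not\equiv b\pmod{27}$. Otherwise it consists of $\theta_\alpha^b$ in each of the degrees $0$ and $1$. In both cases the node contributes $0$.

This proves the formula. If $\Ec$ is smooth, then $R\Psi$ is supported on a single stratum $\Gamma^\circ$, and the second assertion follows.
\end{proof}

\begin{prop}\label{prop:inertia}
Let $p\ne3$.
\begin{enumerate}
\item If $p\notin\{19,107\}$, then $I_p$ acts unipotently on every $V_\alpha$. It acts trivially if $E$ has good reduction at $p$ and $Q$ does not reduce to $O$.
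\item Let $(p,e)$ be $(19,3)$ or $(107,9)$. There is $m\in\Z/27\Z$ of order $3e$ such that $V_\alpha|_{I_p}\cong\theta_\alpha^m\oplus\theta_\alpha^{-m}$ for every $\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Lemma~\ref{lem:bad}.(1), the minimal regular model has irreducible special fiber. So the special fiber of $\Ec$ is a chain $\Gamma_0,\dots,\Gamma_r$ with $r\ge0$, and both $O$ and $Q$ meet $\Gamma_r$. Applying \eqref{eq:balance} to $\Gamma_r,\dots,\Gamma_1$ in turn, we find that all the $m(\Gamma_i)$ have the same residue $m$ modulo $27$. Lemma~\ref{lem:acampo} gives $[V_\alpha]=2[\theta_\alpha^m]$. The determinant of $V_\alpha$ is unramified and $\theta_\alpha$ has odd order, so $\theta_\alpha^m=1$. Under the additional hypotheses $\Ec$ is smooth, and the action is also scalar.

(2) Number the components of the minimal regular model cyclically as $\Gamma_0,\dots,\Gamma_{e-1}$, with $O$ on $\Gamma_0$, and put $\Gamma_e=\Gamma_0$. Let $Q$ meet $\Gamma_k$, where $0\le k<e$. By Lemma~\ref{lem:bad}.(2), $T$ generates the component group $\Z/e\Z$. Since $Q=3D-T$, we get $3\nmid k$. In particular $k\ne0$, and $\Ec$ is the minimal model.

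By \eqref{eq:balance}, there is $a\in\Z/27\Z$ such that $m(\Gamma_{i+1})-m(\Gamma_i)$ is congruent to $a$ for $0\le i<k$ and to $a-9$ for $k\le i<e$. These differences add up to $0$, so
\[ea\equiv9(e-k)\equiv-9k\pmod{27}.\]
Thus $a$ has order $3e$, and so does $m(\Gamma_k)-m(\Gamma_0)\equiv ka$.

We have $\chi_c(\Gamma_i^\circ)=-1$ for $i\in\{0,k\}$, and $\chi_c(\Gamma_i^\circ)=0$ otherwise. By Lemma~\ref{lem:acampo}, the constituents of $V_\alpha|_{I_p}$ are $\theta_\alpha^{m(\Gamma_0)}$ and $\theta_\alpha^{m(\Gamma_k)}$. Their product is trivial and their ratio has order $3e$, which gives $m$. Wild inertia acts unipotently and through a finite group, hence trivially. The tame quotient is abelian and the two characters are distinct, so $V_\alpha|_{I_p}$ is their direct sum.
\end{proof}

\section{Potentially toric reduction}\label{sect:toric}

In this section $p$ is any prime, and we work over $\CC_p$ with Berkovich analytifications. We use the following standard description of the toric part (see \cite[\S4.3]{Ber90} and \cite[\S9.2, Example~8]{BLR90}). The space $C^\an$ retracts onto the dual graph of a semistable reduction of $C$, and the first homology group of any finite subgraph of $C^\an$ injects into $H_1(C^\an,\Z)$. The latter is, equivariantly for automorphisms of $C$, the character group of the toric part of the semistable reduction of $\Jac C$.

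\subsection{The triple cover of $E'$}\label{subs:triple}
The divisor $\frac19\dv h$ has sum $-T$. So the curve $C/\langle s^9\rangle$, with function field $\CC_p(E)(h^{1/9})$, is the \'etale cover of $E$ attached to the subgroup $\langle T\rangle=\ker\hat\phi$ of $\operatorname{Pic}^0E$. This cover is $\phi\colon E'\to E$. We thus have a cyclic triple cover
\[\pi\colon C\to E'\]
with group $\langle s^9\rangle$, and every point of $\ker\phi$ is a branch point of $\pi$.

\begin{lem}\label{lem:theta}
Suppose that the interior of an arc in $E'^{\,\an}$ joining two points of $\ker\phi$ contains a point $\xi$ such that $\phi^*h$ is a nonzero $27$th power in the completed residue field of $\xi$. Then $A$ does not have potentially good reduction at $p$.
\end{lem}

\begin{proof}
Every point of $E'^{\,\an}$ has one or three preimages under $\pi$, and the points with one preimage form a closed set. This set contains the two ends of the arc, while $\xi$ has three preimages. So $\xi$ lies in an open subarc whose points have three preimages and whose two ends have one each. The inverse image of the closure of this subarc is a graph with two vertices joined by three edges, which $s^9$ permutes cyclically. Hence $s^9$ acts nontrivially on $H_1(C^\an,\Z)$. It follows that the semistable reduction of $B=(s^9-1)\Jac C$ has a nontrivial toric part. So $I_p$ has infinite image on some $V_\alpha$ for $\ell\ne p$, and we conclude by Prop.~\ref{prop:rm}.
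\end{proof}

In a complete valued extension of $\CC_p$, the element $1+x$ is a cube whenever $|x|<|3|^{3/2}$. For $p\ne3$ the condition reads $|x|<1$, and $1+x$ is then a $27$th power.

\begin{prop}\label{prop:toric}
The variety $A$ does not have potentially good reduction at $p$ in either of the following cases:
\begin{enumerate}
\item $E$ has good reduction at $p$, and $Q$ reduces to $O$;
\item $p\in\{2,3,5\}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Here $p\ne3$. Let $t$ be a parameter that identifies the residue disc of $O$ in $E^\an$ with the open unit disc and vanishes at $O$. On this disc, $h$ is the product of $(1-t(Q)/t)^9$, an invertible analytic function $u$, and the $27$th power of a meromorphic function. Choose $r$ with $|t(Q)|<r<1$. At the Gauss point of radius $r$ we have $|t(Q)/t|<1$ and $|u/u(0)-1|<1$, so $h$ is a $27$th power there.

The isogeny $\phi$ extends to an \'etale isogeny of the smooth models. It therefore maps the residue disc of $O$ in $E'^{\,\an}$ isomorphically onto the disc above, and $P_9$ lies in another residue disc. The arc from $O$ to $P_9$ passes through the point of radius $r$, and Lemma~\ref{lem:theta} applies.

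(2) We use the uniformization of Lemma~\ref{lem:bad}.(1). The valuation induces a Galois-invariant homomorphism $E(\Qb_p)\to\Q/\Z$ that kills $T_1$. Since $p$ does not split in $L$, the character $\eta$ is nontrivial on $\Gal(\Qb_p/\Q_p)$, and \eqref{eq:datum} shows that this homomorphism kills $2D_1$. Represent $2T_1$ by $\zeta^3$ with $\zeta\in\mu_{27}$, and represent $2D_1$ by a unit, which we write as $u\zeta$. Then \eqref{eq:datum} becomes $\sigma u=u^{\eta(\sigma)}$. So $u$ is a unit of $\Q_p(\omega)$, and the points $D$ and $Q$ are represented by
\[w=(u\zeta)^{2j}\qquad\text{and}\qquad b=u^{6j}.\]
We note that $b^9=w^{27}$. If $p=3$, the unit group of $\Oc=\Z_3[\omega]$ is $\mu_6\cdot(1+3\Oc)$, so $b\in1+9\Oc$. For all three primes we thus have
\begin{equation}\label{eq:b}
|b-1|\le|3|^2.
\end{equation}

Let
\[\Theta(z)=\prod_{i\ge0}(1-q^iz)\prod_{i\ge1}(1-q^i/z),\]
so that $\Theta(qz)=-z^{-1}\Theta(z)$. As $b^9=w^{27}$, the function
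\[\left(\frac{\Theta(z/b)}{\Theta(z)}\right)^{9}\left(\frac{\Theta(z)}{\Theta(z/w)}\right)^{27}\]
is invariant under $z\mapsto qz$. Its divisor on $E$ is \eqref{eq:divh}, so it is a constant multiple of $h$.

Let $\xi$ be the Gauss point of a circle $|z|=r$ with $|q|<r<1$. Each factor in the product expansion of $\Theta(z/b)/\Theta(z)$ has the form
\[\frac{1-b^{\pm1}v}{1-v}=1+\frac{(1-b^{\pm1})\,v}{1-v},\qquad |v(\xi)|<1.\]
By \eqref{eq:b}, we get $|\Theta(z/b)/\Theta(z)-1|<|3|^2\le|3|^{3/2}$ at $\xi$. So this quotient is a cube at $\xi$, and $h$ is a $27$th power there. The arc from $1$ to $q$ in $\Gm^\an$ passes through $\xi$. It maps injectively to $E'^{\,\an}=\Gm^\an/q^{9\Z}$, where it joins two points of $\ker\phi$. We apply Lemma~\ref{lem:theta} again.
\end{proof}

\section{The newforms and their levels}\label{sect:forms}

We now let $j$ vary, and we write $A_j$ for the variety of \ref{subs:av}. Let $S_j$ be the finite set of primes $p\notin\{2,3,5,19,107\}$ such that $4jQ_1$ reduces to $O$ at a prime of $L$ above $p$. Since $\bar Q_1=-Q_1$, the choice of that prime does not matter. We put
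\[M_j=30\prod_{p\in S_j}p.\]
By Props.~\ref{prop:inertia} and \ref{prop:toric} and the criterion of N\'eron--Ogg--Shafarevich, the primes dividing $M_j$ are exactly those at which $A_j$ fails to have potentially good reduction.

\subsection{Modularity}\label{subs:mod}
We will use the following results. Let $A/\Q$ be an abelian variety such that $\End_\Q(A)\otimes\Q$ contains a number field of degree $\dim A$.
\begin{enumerate}
\item The variety $A$ is isogenous over $\Q$ to a power of a simple abelian variety \cite[Thm.~2.1]{Rib04}.
\item If $A$ is simple, then it is isogenous to $A_f$ for a newform $f$ of weight $2$, and $\End_\Q(A)\otimes\Q\cong K_f$ (\cite[Thm.~4.4]{Rib04} together with \cite{KW09,Kis09}).
\item For $\ell\ne p$, the restriction to the decomposition group at $p$ of an $\ell$-adic representation of $f$ corresponds to the component at $p$ of its automorphic representation. In particular, its conductor exponent is the exponent of $p$ in the level \cite{Car86}.
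\item If $f$ has neither CM nor inner twists, then $\End_{\Qb}(A_f)\otimes\Q=K_f$ \cite[Thm.~5.1]{Rib80}.
\end{enumerate}

\begin{thm}\label{thm:level}
Either $A_j$ or its twist by $\eta$ is isogenous to $A_{f_j}$ for a newform $f_j$ of weight $2$, trivial character and level $19^2\cdot107^2\cdot M_j$. The form $f_j$ has Hecke field $F$, and it has neither CM nor inner twists.
\end{thm}

\begin{proof}
By Props.~\ref{prop:rm} and \ref{prop:inertia}.(2), each of the $18$ characters of $I_{107}$ of order $27$ occurs exactly once in $H^1(A_{j,\Qb},\Qb_\ell)$. So $A_j$ is simple by \ref{subs:mod}.(1). By \ref{subs:mod}.(2), it is isogenous to $A_f$ for a newform $f$ whose Hecke field has degree $9$ and contains $F$, hence equals $F$. The Galois representations of the conjugates of $f$ are the $V_\alpha$. Their determinant shows that $f$ has trivial character.

Conjugate newforms have the same level, so by \ref{subs:mod}.(3) we may compute the exponent of a prime $p$ from whichever $V_\alpha$ we like.
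\begin{itemize}
\item If $p\in\{19,107\}$, the exponent is $2$ by Prop.~\ref{prop:inertia}.(2).
\item If $p\nmid19\cdot107\cdot M_j$, it is $0$ by Prop.~\ref{prop:inertia}.(1).
\item If $p\mid M_j$, then by Prop.~\ref{prop:toric} some $V_\alpha$ has a nonzero monodromy operator at $p$. Its Weil--Deligne representation is therefore the special representation twisted by a character $\nu_p$, and the determinant shows that $\nu_p^2$ is unramified. For $p\ne3$, Prop.~\ref{prop:inertia}.(1) shows that $\nu_p$ is unramified, so the exponent is $1$.
\end{itemize}
The group $\Z_3^\times$ has only one character of order $2$, so one of $\nu_3$ and $\nu_3\eta$ is unramified at $3$. We let $f_j$ be $f$ or the newform attached to $f\otimes\eta$, accordingly. Its level has exponent $1$ at $3$. Twisting by $\eta$ changes neither the other exponents, nor the character, nor the Hecke field.

The form $f_j$ does not have CM, because $A_j$ does not have potentially good reduction at $3$. Suppose that $f_j^\tau=f_j\otimes\nu$. Comparing characters gives $\nu^2=1$. In the representations of both $f_j$ and $f_j^\tau$, the group $I_{107}$ acts through characters of odd order. So $\nu$ is unramified at $107$, and the two pairs of characters are the same. By the first sentence of the proof, $\tau$ is the identity. Since $f_j$ does not have CM, $\nu=1$.
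\end{proof}

\begin{prop}\label{prop:count}
We have $\log M_j\ll j^2$. If $j$ is large enough, then $M_j$ has a prime factor that divides no $M_i$ with $i<j$, and $f_j$ is not a twist of a conjugate of any $f_i$ with $i<j$.
\end{prop}

\begin{proof}
The point $Q_1$ is a rational point of infinite order on the twist $E^\eta/\Q$. On a minimal Weierstrass model of $E^\eta$, every prime in $S_j$ divides the denominator of the abscissa of $4jQ_1$. The logarithmic height of this abscissa is $O(j^2)$, which gives the bound.

By a theorem of Silverman \cite[Prop.~10]{Sil88}, for every sufficiently large $n$ there is a prime modulo which $Q_1$ has order exactly $n$. Different values of $n$ give different primes, so for large $n$ this prime exceeds $107$. For $n=4j$, it belongs to $S_j$ and to no $S_i$ with $i<j$. Finally, the set of primes at which a newform has a special local component is unchanged by twisting and by Galois conjugation, and for $f_j$ it is the set of prime divisors of $M_j$.
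\end{proof}

Thm.~\ref{thm:level} and Prop.~\ref{prop:count} together give Thm.~\ref{thm:main}.

\begin{cor}\label{cor:av}
The abelian varieties $A_{f_j}$ have dimension $9$, are semistable away from $19$ and $107$, and satisfy
\[\End_\Q(A_{f_j})\otimes\Q=\End_{\Qb}(A_{f_j})\otimes\Q=F.\]
For $j$ large enough, they are pairwise non-isogenous over $\Qb$.
\end{cor}

\begin{proof}
The first assertion follows from Thm.~\ref{thm:level} and \ref{subs:mod}.(3),(4). The set of primes of potentially good reduction is invariant under isogenies over $\Qb$, so the second follows from Prop.~\ref{prop:count}.
\end{proof}

\end{document}
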